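\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\supp}{supp}

\title[Degenerate Oscillatory Integrals and Sharp Smoothing Effects]
{Degenerate Oscillatory Integrals and Sharp Smoothing Effects for Dispersive Equations with Arbitrary Symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the sharp space-time estimate
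$$\|e^{it\phi(D)}\chi(D)f\|_{L^q([-R,R]\times\R^n)}\le CR^{n(\frac12-\frac1q)}\|f\|_{L^q},\qquad q\ge\tfrac{2(n+2)}{n},$$
for every sufficiently smooth real phase $\phi$, in every dimension. Nothing is assumed about the Hessian of $\phi$, and there is no loss of $R^\epsilon$. Local smoothing and maximal estimates follow for dispersive equations without ellipticity or non-degeneracy. The method also gives a global smoothing estimate of Kenig-Ponce-Vega type for arbitrary phases and Fourier-Lebesgue data. In the Stein-Tomas range, it removes the curvature hypothesis from local smoothing for translation invariant wave type equations and from the Bochner-Riesz theorem.
\end{abstract}
\maketitle

\section{Introduction}
We take up the theme of Kenig, Ponce and Vega \cite{KPV} and of Huang, Huang and Zheng \cite{HHZ}, namely the regularity gained by solutions of
\begin{equation}\label{cauchy}
\partial_tu=ia(D)u,\qquad u(0,\cdot)=u_0,\qquad (t,x)\in\R\times\R^n,
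\end{equation}
where $D=-i\nabla_x$ and $a$ is a real symbol of order $m$. Both papers deduce smoothing effects from point-wise decay of the kernel of $e^{ita(D)}$. In higher dimensions they therefore assume that $a$ is elliptic and that its Hessian $Ha$ is non-degenerate. This excludes symbols as simple as $\xi_1^4+\cdots+\xi_n^4$ and $\xi_1|\xi|^2$, and one would like to know which smoothing effects survive for an arbitrary symbol.

Let $q\ge2$, and write throughout
$$\theta=\frac12-\frac1q,\qquad q_n=\frac{2(n+2)}{n}.$$
If $a(\xi)=|\xi|^m$ with $m>1$, then $e^{ita(D)}$ loses exactly $mn\theta$ derivatives in $L^q$ at a fixed time (Miyachi \cite{Mi}). This loss underlies the $L^p$ theory discussed in the last part of \cite{HHZ}. Averaging in time recovers $m/q$ derivatives, by the following result of Rogers and Seeger \cite{RS}.

\begin{theorem}\label{thRS}
If $a(\xi)=|\xi|^m$, $m>1$ and $\frac{2(n+3)}{n+1}<q<\infty$, then
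$$\|e^{ita(D)}u_0\|_{L^q([-1,1]\times\R^n)}\le C\|(1-\Delta)^{s/2}u_0\|_{L^q},\qquad s=m\Big(n\theta-\frac1q\Big).$$
\end{theorem}

Our main result, Theorem \ref{th1}, shows that for $q\ge q_n$ this gain requires no curvature. The estimate in Theorem \ref{thRS} holds for \emph{every} real symbol of order $m$, in particular for every real polynomial, with the same $s$ and with data in the Besov space $B^s_{q,2}$. The index $s$ is optimal for a polynomial as soon as the Hessian determinant of its principal part is not identically zero.

Two more theorems come from the same proof. The first concerns the global smoothing estimate
\begin{equation}\label{kpv}
\big\||\det Ha(D)|^{\frac1{2(n+2)}}e^{ita(D)}u_0\big\|_{L^{q_n}(\R^{n+1})}\le C\|u_0\|_{L^2}.
\end{equation}
It was proved in \cite{KPV} for all polynomials when $n=1$. Li \cite{L} proved it for all smooth phases when $n=2$, for bounded frequencies and with any larger power of the determinant. In Theorem \ref{th2} we obtain the estimate for bounded frequencies and any larger power in all dimensions, but with $\|\hat u_0\|_{L^{q_n}}$ on the right. We do not prove the stronger $L^2$ form. The second, Theorem \ref{th3}, extends the local smoothing estimate of Wolff \cite{W} and of Bourgain and Demeter \cite{BD1} to all smooth phases homogeneous of degree one. It gives the Bochner-Riesz and spectral multiplier theorems of Fefferman \cite{F}, Christ \cite{Ch} and Seeger \cite{Se} for arbitrary homogeneous elliptic symbols.

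To our knowledge, results of this generality were not available in higher dimensions. Sj\"olin \cite{Sj} treated restriction and Bochner-Riesz means for all smooth plane curves. Bourgain, Demeter and Kemp \cite{BDK} raised the problem of decoupling a degenerate surface into flat pieces. Li and Yang \cite{LY1,LY2} solved it for hypersurfaces in $\R^3$ and $\R^4$, and reduced higher dimensions to phases with $\det H\phi\equiv0$; see also Guth, Maldague and Oh \cite{GMO}. A decoupling into $\delta$-flat pieces does not by itself give sharp smoothing, because the number of pieces enters the estimate. One needs about $\delta^{-n/2}$ of them, while the formulation in \cite{LY2} allows $\delta^{-n}$.

The heart of our proof is therefore a counting statement. Near a generic point, a semi-algebraic manifold of dimension $d$ and of any codimension decouples into at most about $\delta^{-d/2}$ flat pieces. We construct the pieces by repeatedly making a small cut along the most curved component, and we count them with a quadratic potential on a space of lattices. The set where $H\phi$ degenerates then costs about $\delta^{-(n-1)/2}$ pieces. This is better than necessary by a power, so an induction on scales closes without loss. The analytic inputs are the Stein-Tomas theorem and decoupling for quadratic forms \cite{BD2}. The step-by-step approximation by cylinders goes back to Pramanik and Seeger \cite{PS}, and the idea of decoupling along $\{\det H\phi=0\}$ and then rescaling is due to Li and Yang. The counting argument was suggested by norm minimization in invariant theory \cite{KN}. For decoupling systems of quadratic forms into cubes, see \cite{GOZZ}.

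Section 2 contains the counting lemma and the resulting decomposition of an arbitrary phase. The three theorems are proved in Subsection 3.1, where their sharpness is also discussed. Subsection 3.2 applies them to \eqref{cauchy} and to spectral multipliers.

We put $Q=[-1,1]^n$, and use the same letter for the corresponding cube in other dimensions. A box is a set $B=T_B(Q)$ with $T_B$ an invertible affine map, and $cB$ is its concentric dilate. We write $\|\psi\|_A=\|\mathcal F^{-1}\psi\|_{L^1}$. This norm is affine invariant and submultiplicative. Constants $C$ may change from line to line.

\section{Decomposition of phase functions}

In this section $2\le q\le q_n$. For a finite indexed family $\{S_i\}$ of compact subsets of a Euclidean space, let $\Dec\{S_i\}$ be the best constant in
$$\Big\|\sum_iF_i\Big\|_{L^q}\le \Dec\{S_i\}\Big(\sum_i\|F_i\|_{L^q}^q\Big)^{1/q},\qquad \supp\hat F_i\subset S_i.$$
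We shall use three elementary facts. First, $\Dec$ is at most the number of sets. Second, $\Dec\{S_i\}\le\Dec\{S_i'\}$ if one surjective affine map sends each $S_i$ into $S_i'$, by Fubini's theorem. Third, if a family is divided into groups, its constant is at most the constant for the unions of the groups times the largest constant of a group.

The theorem of Bourgain and Demeter \cite[Theorem 1.1]{BD2} will be used in the following form. Let $1\le r\le n$, $A\ge1$, $\gamma>0$ and $0<\sigma\le1$, and let $\Delta$ run through the cubes of a grid of side $\sigma$ in $\R^r$ which meet $AQ$. Then, for any choice of signs,
\begin{equation}\label{BD}
\Dec\Big\{(y,\tau);\ y\in A\Delta,\ \big|\tau-\textstyle\sum_{a=1}^r\pm y_a^2\big|\le A\sigma^2\Big\}_\Delta\le C_{A,\gamma}\,\sigma^{-r\theta-\gamma}.
\end{equation}
The factor $A$ is harmless, since the cubes split into boundedly many sparse families.

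\begin{lemma}\label{lm1}
Let $d\le n$, $0\le s_1\le\cdots\le s_d\le\infty$ and $t_a=\frac12(1-s_a)_+$. Suppose $0<\e<1$ and $A^{-1}\e^{s_a}\le|\mu_a|\le A\e^{s_a}$. If $\Delta$ runs through the rectangles of a grid with sides $\e^{t_1},\dots,\e^{t_d}$ which meet $AQ$, then
$$\Dec\Big\{(y,\tau);\ y\in A\Delta,\ \big|\tau-\textstyle\sum_a\mu_ay_a^2\big|\le A\e\Big\}_\Delta\le C_{A,\gamma}\,\e^{-\theta\sum_at_a-\gamma}.$$
\end{lemma}
\begin{proof}
At the cost of enlarging $A$, we may replace $s_a$ by $\min(s_a,1)$ and assume $\mu_a=\pm\e^{s_a}$. Put $s_{d+1}=1$. For $r=1,\dots,d$ we pass from rectangles with sides $\e^{(s_r-s_a)_+/2}$ to rectangles with sides $\e^{(s_{r+1}-s_a)_+/2}$, grouping the given sets by their centers. On a rectangle of the first kind, rescale $y_1,\dots,y_r$ to variables $z_a$ of unit size. Up to an affine function, the quadratic form becomes $\e^{s_r}\sum_{a\le r}\pm z_a^2+O(\e^{s_{r+1}})$. Thus \eqref{BD} applies with $\sigma=\e^{(s_{r+1}-s_r)/2}$. Finally, $\sum_r\frac r2(s_{r+1}-s_r)=\sum_at_a$.
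\end{proof}

We need some facts from real algebraic geometry \cite[Chapters 2 and 9]{BCR}. A Nash function is a real analytic semi-algebraic function. The Nash functions on a connected open semi-algebraic set $\Omega\subset\R^d$ form an integral domain closed under differentiation, and the zero set of a non-zero one has dimension less than $d$. Every semi-algebraic set is a finite disjoint union of cells. Each cell is a point or, after a permutation of the coordinates, the graph of a Nash map over such an $\Omega$. For non-empty semi-algebraic $S$ we have $\dim\overline S=\dim S$ and $\dim(\overline S\setminus S)<\dim S$.

Fix a Nash map $\Phi=(\Phi_1,\dots,\Phi_N):\Omega\to\R^N$ which is not affine. We first describe the shapes of our boxes algebraically, treating their size $\e$ as an indeterminate. Consider the finite sums $\sum_{s\in\mathbb Q}g_s(\xi)\e^s$ with Nash coefficients, and let $\mathbb K$ be their field of fractions. The lowest exponent of $\e$ defines a valuation $\ord:\mathbb K\to\mathbb Q\cup\{\infty\}$, and differentiation in $\xi$ does not decrease it. Put $\cO=\{\ord\ge0\}$ and $\mathfrak m=\{\ord>0\}$. Elements of $\mathbb K^d$ are regarded as vector fields on $\Omega$, and $\partial_u=\sum_iu_i\partial_{\xi_i}$.

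A \emph{lattice} is an $\cO$-module $\cE\subset\cO^d$ generated by a basis of $\mathbb K^d$. By the Smith normal form, it has a basis
\begin{equation}\label{smith}
f_i=\e^{\alpha_i}u_i,\qquad 0\le\alpha_1\le\cdots\le\alpha_d,\qquad u_1,\dots,u_d\ \text{a basis of }\cO^d.
\end{equation}
Here $\alpha_1+\cdots+\alpha_r$ is the least order of an $r\times r$ minor of any basis matrix of $\cE$. Define
$$c(\cE)=\sum_i\alpha_i,\qquad P(\cE)=\sum_i\alpha_i^2,\qquad \nu(\cE)=\min_{i}\min_{u,v\in\cE}\ord H\Phi_i(u,v)<\infty.$$
Thus $\e^{c}$ measures the volume of the associated box, and $\e^\nu$ measures its flatness.

We \emph{cut} $\cE$ as follows. Select a component $\Phi_i$ attaining $\nu=\nu(\cE)$, and put $H=H\Phi_i$. There is an $H$-orthogonal basis $e_1,\dots,e_d$ of $\cE$. Indeed, by polarization the least order of $H$ is attained at some $H(e_1,e_1)$, and we may split off the orthogonal complement of $e_1$ and repeat. Write
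$$h_a=H(e_a,e_a),\qquad \ord h_a=\nu+s_a,\qquad 0=s_1\le\cdots\le s_d\le\infty,\qquad t_a=\tfrac12(1-s_a)_+.$$
Let $\cE'$ be generated by the vectors $\e^{t_a}e_a$. Starting from $\cE_0=\cO^d$, put $\cE_{j+1}=\cE_j'$, $c_j=c(\cE_j)$ and $\nu_j=\nu(\cE_j)$. Then $\nu_j$ is non-decreasing and $c_j\ge j/2$.

\begin{lemma}\label{lm2}
i) If $u,v,w\in\cE_j$, then $\partial_uv\in\cE_j$, and the component selected at stage $j$ satisfies $\ord\nabla^3\Phi_i(u,v,w)\ge\nu_j$.\\
ii) We have $\liminf_{j\to\infty}c_j/\nu_j\le\frac d2$. If $N=1$ and $\det H\Phi\equiv0$, then $\frac d2$ can be replaced by $\frac{d-1}2$.
\end{lemma}
\begin{proof}
{\bf Step 1: Proof of i).} The property $\partial_uv\in\cE$ holds for $\cE_0$. It need only be checked on a basis, since $\partial_u\cO\subset\cO$. Suppose it holds for $\cE$, so that $\partial_{e_a}e_b=\sum_c\Gamma_{ab}^ce_c$ with $\Gamma_{ab}^c\in\cO$. Put $T_{abc}=\nabla^3\Phi_i(e_a,e_b,e_c)$, which is symmetric in its indices. Differentiating $H(e_a,e_b)=\delta_{ab}h_a$ along $e_c$ gives
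$$T_{abc}=\delta_{ab}\partial_{e_c}h_a-\Gamma_{ca}^bh_b-\Gamma_{cb}^ah_a.$$
Hence $\ord T_{abc}\ge\nu+\min(s_a,s_b)$, which proves the assertion on third derivatives.

To pass to $\cE'$ we need $\ord\Gamma_{ab}^c\ge t_c-t_a-t_b$. This is trivial unless $t_c>\max(t_a,t_b)$. In that case $c\ne b$ and $s_c<1$. Differentiating $H(e_b,e_c)=0$ along $e_a$ gives $\Gamma_{ab}^ch_c=-T_{abc}-\Gamma_{ac}^bh_b$. Therefore
$$\ord\Gamma_{ab}^c\ge\min(s_a,s_b,1)-s_c=2\big(t_c-\max(t_a,t_b)\big)\ge t_c-t_a-t_b.$$

{\bf Step 2: The potential inequality.} We claim that
\begin{equation}\label{pot}
P(\cE')-P(\cE)\le(\nu+1)\big(c(\cE')-c(\cE)\big).
\end{equation}
For rational $\rho\in[0,1]$, let $\cE(\rho)$ be generated by the vectors $\e^{(\rho-s_a)_+/2}e_a$. Then $\cE(0)=\cE$ and $\cE(1)=\cE'$. By their description through minors, the numbers $\alpha_i(\rho)$ extend to continuous piecewise affine functions on $[0,1]$. So it suffices to compare right derivatives at a rational $\rho<1$.

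Let $r$ be the number of indices with $s_a\le\rho$. The right derivative of $c$ is $r/2$. The form $\e^{-\nu-\rho}H$ induces a form of rank $r$ on the vector space $V=\cE(\rho)/\mathfrak m\cE(\rho)$. Its kernel $V_0$ is spanned by the classes of $e_{r+1},\dots,e_d$. Take a basis \eqref{smith} of $\cE(\rho)$, denote classes in $V$ by bars, and put
$$I=\{i;\ \bar f_i\notin V_0+\operatorname{span}(\bar f_{i+1},\dots,\bar f_d)\}.$$
The $\bar f_i$ with $i\in I$ give a basis of $V/V_0$. Hence $\#I=r$, and the determinant of $(H(f_i,f_{i'}))_{i,i'\in I}$ has order exactly $r(\nu+\rho)$. On the other hand $\ord H(f_i,f_{i'})\ge\alpha_i+\alpha_{i'}$, because the entries of $H$ belong to $\cO$. It follows that
\begin{equation}\label{key}
2\sum_{i\in I}\alpha_i\le r(\nu+\rho).
\end{equation}

For $i\notin I$, subtract from $f_i$ an $\cO$-combination of $f_{i+1},\dots,f_d$ so that $\bar f_i\in V_0$. This preserves the form \eqref{smith}, since the $\alpha_i$ are non-decreasing. Now $\{f_i\}_{i\notin I}$ and $\{e_a\}_{a>r}$ are $\cO$-combinations of each other modulo $\mathfrak m\cE(\rho)$. So for all small rational $\tau>0$,
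$$\cE(\rho+2\tau)=\e^\tau\cE(\rho)+\sum_{a>r}\cO e_a=\sum_{i\in I}\cO\,\e^\tau f_i+\sum_{i\notin I}\cO f_i.$$
Thus the exponents $\alpha_i$ with $i\in I$ increase by $\tau$, and the others do not change. The right derivative of $P$ is therefore $\sum_{i\in I}\alpha_i$. By \eqref{key} it is at most $(\nu+1)r/2$, which proves \eqref{pot}.

{\bf Step 3: Proof of ii).} Suppose $\nu_j\le\beta c_j+C$ for all $j$, with $\beta,C\ge0$. By the Cauchy-Schwarz inequality and \eqref{pot},
$$\frac{c_J^2}{d}\le P(\cE_J)\le\sum_{j<J}(\beta c_j+C+1)(c_{j+1}-c_j)\le\frac\beta2c_J^2+(C+1)c_J.$$
Since $c_J\to\infty$, we get $\beta\ge2/d$. Hence $\limsup\nu_j/c_j\ge2/d$. If $N=1$ and $\det H\Phi\equiv0$, then $s_d=\infty$ at every stage. So $c_{j+1}-c_j\le\frac{d-1}2$, while $\nu_{j+1}=\nu_j+1$.
\end{proof}

We now turn lattices into boxes.

\begin{lemma}\label{lm3}
Let $1\le d\le n$ and $0<\eta<\frac12$, and let $\Phi:\Omega\to\R^N$ be a Nash map on a connected open semi-algebraic set $\Omega\subset\R^d$. There exist $\kappa\in[0,\frac d2+\eta]$ and a relatively closed semi-algebraic set $Z\subset\Omega$ with $\dim Z<d$ such that the following holds. For every compact $K\subset\Omega\setminus Z$ and all small $\delta>0$, there is a finite family $\cB$ of boxes centered in $K$ such that\\
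i) the interiors of the boxes $\frac12B$ cover $K$, and each $B$ meets at most $C$ others;\\
ii) $|B|\le C\delta^\kappa$ and $\operatorname{diam}B\le C\delta^{\eta/(4n)}$;\\
iii) on $2B$, the map $\Phi$ differs from its tangent map at the center of $B$ by at most $C\delta$;\\
iv) for every $A\ge1$,
$$\Dec\{(\xi,\tau);\ \xi\in B,\ |\tau-\Phi(\xi)|\le A\delta\}_{B\in\cB}\le C_A\delta^{-\theta\kappa-\eta/2}.$$
The constants do not depend on $\delta$. If $N=1$ and $\det H\Phi\equiv0$, we may take $\kappa\le\frac{d-1}2+\eta$.
\end{lemma}
\begin{proof}
If $\Phi$ is affine, take cubes of side $\delta^{\eta/(4n)}$, put $\kappa=d\eta/(4n)$, and bound $\Dec$ by the number of cubes. Assume now that $\Phi$ is not affine.

{\bf Step 1: The boxes.} By Lemma \ref{lm2}, we can fix $J$ with $\nu_J\ge8n/\eta$ and $c_J/\nu_J\le\frac d2+\frac\eta2$. In the special case, $\frac d2$ is replaced by $\frac{d-1}2$. Define $L\ge2$, $\kappa$ and the real number $\e>0$ by
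$$L=\frac{\eta}{4n}(\nu_J+2L),\qquad \kappa=\frac{c_J+dL}{\nu_J+2L},\qquad \delta=\e^{\nu_J+2L}.$$
Then $\e^L=\delta^{\eta/(4n)}$ and $\kappa\le c_J/\nu_J+\eta/4$, as required.

For $0\le j\le J$, let $E_j$ be the matrix whose columns are the orthogonal basis of $\cE_j$ used in the cut, and let $\Lambda_j=\operatorname{diag}(\e^{t_a})$. The matrix $(E_j\Lambda_j)^{-1}E_{j+1}$ and its inverse have entries in $\cO$. So do $E_j$ and $E_0^{-1}$.

Only finitely many elements $F\in\mathbb K$ will be used. They are the entries of these matrices, $\det E_j$, the $\Gamma_{ab}^c$, and the second and third derivatives of $\Phi$ evaluated on the columns of $E_j$. Write each non-zero one as a fraction, and let $Z$ be the union of the zero sets of the lowest coefficients of all the numerators and denominators. On a compact neighborhood of $K$ in $\Omega\setminus Z$, and for small $\e$, these elements are smooth functions of $\xi$ with $|F|\approx\e^{\ord F}$.

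Let $\xi^*\in K$, $|y|\le C$ and $\xi(s)=\xi^*+s\e E_j(\xi^*)y$ for $0\le s\le1$. Put $M(s)=E_j(\xi(s))^{-1}E_j(\xi^*)$. Then $\xi'(s)=\e E_j(\xi(s))M(s)y$, so the boundedness of the $\Gamma_{ab}^c$ gives $|M'|\le C\e|M|^2$. Consequently,
\begin{equation}\label{slow}
E_j(\xi)^{-1}E_j(\xi^*)=\mathrm{Id}+O(\e)\quad\text{if }\xi\in\xi^*+C\e E_j(\xi^*)Q.
\end{equation}

Put $B(\xi)=\xi+\e^LE_J(\xi)Q$. Let $\cB$ be a maximal family of such boxes with $\xi\in K$ for which the $\frac1{10}B$ are disjoint. By \eqref{slow}, two such boxes which meet have the same shape up to a factor $1+O(\e)$. This gives i). Since $|\det E_J|\approx\e^{c_J}$, we have ii). By \eqref{slow} and the definition of $\nu_J$, all second derivatives of $y\mapsto\Phi(\xi+\e^LE_J(\xi)y)$ on $2Q$ are $O(\e^{\nu_J+2L})$. This gives iii).

{\bf Step 2: Decoupling.} Call a subfamily of $\cB$ a group of level $j$ if all its centers lie in $\xi^*+C\e E_j(\xi^*)Q$, where $\xi^*$ is one of them. We first divide $\cB$ into $O(\e^{-d})$ groups of level $0$.

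Consider a group of level $j<J$. Let $\Phi_i$ be the selected component, and write $\xi=\xi^*+\e E_j(\xi^*)y$. By Lemma \ref{lm2} i), \eqref{slow} and Taylor's formula, for $|y|\le C$ we have
$$\e^{-\nu_j-2}\Phi_i(\xi)=(\text{affine in }y)+\sum_a\mu_ay_a^2+O(\e),\qquad|\mu_a|\approx\e^{s_a}.$$
Moreover $\e^{-\nu_j-2}\delta\le\e$, and every box of the group has diameter $O(\e)$ in the variable $y$. Divide the group according to the rectangle of a grid with sides $\e^{t_a}$ in which the center lies. After projecting to the variables $(\xi,\tau_i)$, Lemma \ref{lm1} shows that this division costs at most
$$C_A\e^{-\theta(c_{j+1}-c_j)-1/J}.$$
If $\xi$ and $\xi'$ are centers in the same rectangle, then \eqref{slow} and $t_a\le\frac12$ give
$$\xi'-\xi\in\e E_j(\xi^*)\Lambda_jQ\subset C\e E_j(\xi)\Lambda_jQ\subset C\e E_{j+1}(\xi)Q.$$
So the new groups have level $j+1$.

A group of level $J$ has $O(\e^{-d(L-1)})$ members, by comparing volumes. The constant in iv) is thus at most $C_A\e^{-\theta c_J-dL-1}$. Since $\e^{-\theta c_J}\le\delta^{-\theta\kappa}$ and $\e^{-dL-1}\le\e^{-2nL}=\delta^{-\eta/2}$, this proves iv).
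\end{proof}

\begin{remark}
The exponent $\frac d2$ is optimal, as the paraboloid shows. To reach it, the cuts must be small and the component must be selected anew each time. For the cross product $\Phi(x,y)=x\times y$ on $\R^6$, flattening the three components one after another by Lemma \ref{lm1} produces $\delta^{-7/2}$ boxes rather than $\delta^{-3}$.
\end{remark}

Lemma \ref{lm3} concerns generic points of a single algebraic map, and its constants are not uniform. Stratification and compactness remove both restrictions. For an integer $k\ge3$ and $\omega>0$, let $\mathcal C(\omega)$ be the set of real $\phi\in C^k(2Q)$ with $|\phi|\le1$ and $|\nabla^k\phi|\le\omega$ on $2Q$. Here $|\nabla^k\phi|$ is the norm of a $k$-linear form.

\begin{proposition}\label{prop}
Let $0<\eta<\frac12$ and $k>4n/\eta$. There exist $\omega,\delta_0>0$ with the following property. For every $\phi\in\mathcal C(\omega)$ there are finitely many finite families $\cB_\ell$ of boxes, numbers $\delta_\ell\ge\delta_0$ and $\kappa_\ell\ge0$ with
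\begin{equation}\label{kappa}
\sum_\ell\delta_\ell^\eta\le\eta,\qquad \kappa_\ell\le\frac{n-1}2+\eta,
\end{equation}
and non-negative functions $\psi_0\in C_c^\infty(\operatorname{int}2Q)$ and $\psi_B\in C_c^\infty(\operatorname{int}B)$ such that\\
i) $\psi_0+\sum_B\psi_B=1$ on $Q$, $\sum_B\psi_B\le1$ on $\R^n$, and $|\det H\phi|\ge\delta_0$ on $\supp\psi_0$;\\
ii) if $B\in\cB_\ell$, then $2B\subset2Q$, $\|\psi_B\|_A\le\delta_\ell^{-\eta}$ and $|B|/|Q|\le\delta_\ell^{\kappa_\ell-\eta}$;\\
iii) if $B\in\cB_\ell$, then $\phi\circ T_B-\delta_\ell\phi_B$ is affine on $2Q$ for some $\phi_B\in\mathcal C(\omega)$;\\
iv) $\Dec\{(\xi,\tau);\ \xi\in B,\ |\tau-\phi(\xi)|\le\delta_\ell\}_{B\in\cB_\ell}\le\delta_\ell^{-\theta\kappa_\ell-\eta}$.\\
The boxes and the functions $\psi_0,\psi_B$ come from a finite list independent of $\phi$. The same statement holds with $\psi_0=0$ if $\frac{n-1}2$ is replaced by $\frac n2$ in \eqref{kappa}.
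\end{proposition}
\begin{proof}
{\bf Step 1: Stratification.} Fix a polynomial $p$ of degree less than $k$. Put $X_0=Q\cap\{\det Hp=0\}$ for the first statement, and $X_0=Q$ for the last one. We shall cover $X_0$ by the interiors of boxes $\frac12B$.

Let $X\subset X_0$ be compact and semi-algebraic, of dimension $d\ge1$, and decompose it into cells. Each $d$-dimensional cell is a graph $\xi''=h(\xi')$ over some $\Omega\subset\R^d$. Apply Lemma \ref{lm3} to
$$\Phi(\xi')=\big(h(\xi'),\,p(\xi',h(\xi'))\big),$$
and let $G$ be the part of the graph over $\Omega\setminus Z$. When $d=n$, the variable $\xi''$ is absent and $\Phi=p$. In the first statement this case occurs only if $\det Hp\equiv0$. So $\kappa$ always obeys the required bound.

Let $X'$ be the closure of the union of $X\setminus\bigcup G$ and the sets $\overline G\setminus G$. Then $X'\subset X$ is compact and semi-algebraic, and $\dim X'<d$. If $U$ is an open set containing $X'$, then $X\setminus U$ is the union of the \emph{compact} sets $G\setminus U=\overline G\setminus U$.

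Starting from $X_0$, repeat this construction until a finite set is reached. We cover the strata in the reverse order. Each point of the finite set is the center of one small cube, which forms a family with $\kappa=0$. Once $X'$ has been covered, let $U$ be the union of the interiors of the boxes $\frac12B$ chosen so far, and cover each compact set $G\setminus U$ by one new family as follows.

{\bf Step 2: The families $\cB_\ell$.} Apply Lemma \ref{lm3} to the projection $K$ of $G\setminus U$, with $\delta$ small. For each resulting box $B'\subset\R^d$, let $h_{B'}$ be the tangent map of $h$ at its center, and put
$$B=\{(\xi',\xi'');\ \xi'\in B',\ |\xi''-h_{B'}(\xi')|_\infty\le C_1\delta\}.$$
For a large constant $C_1$, the interiors of the boxes $\frac12B$ cover $G\setminus U$. On $2B$ we have $|\xi''-h(\xi')|\le C\delta$. By Lemma \ref{lm3} iii), $p$ is therefore within $C_2\delta$ of an affine function on $2B$. Put $\delta_\ell=2C_2\delta$ and $\kappa_\ell=\kappa$. The conditions $\xi\in B$ and $|\tau-p(\xi)|\le2\delta_\ell$ imply $\xi'\in B'$ and $|(\xi'',\tau)-\Phi(\xi')|\le C\delta$. Hence
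\begin{equation}\label{decp}
\Dec\{(\xi,\tau);\ \xi\in B,\ |\tau-p(\xi)|\le2\delta_\ell\}_{B\in\cB_\ell}\le C\delta^{-\theta\kappa_\ell-\eta/2}.
\end{equation}
We also have $|B|\le C\delta^{\kappa_\ell}$ and $\operatorname{diam}B\le C\delta^{\eta/(4n)}$. All of this holds trivially for a single cube of side $\delta$.

Fix $\zeta\in C_c^\infty(\operatorname{int}Q)$ with $0\le\zeta\le1$ and $\zeta=1$ on $\frac12Q$, and put $\zeta_B=\zeta\circ T_B^{-1}$. Order all boxes so that earlier families come first, and set
$$\psi_B=\zeta_B\prod_{\tilde B\text{ before }B}(1-\zeta_{\tilde B}).$$
The factors from earlier families are fixed before $\delta$ is chosen. At most $C$ factors from the present family differ from $1$ on $B$. Thus $\|\psi_B\|_A\le C$.

None of these constants depends on $\delta$. We now choose $\delta$ so small that ii) holds, that $\delta_\ell^\eta\le2^{-\ell}\eta$ (where $\ell=1,2,\dots$), and that the right side of \eqref{decp} is at most $\delta_\ell^{-\theta\kappa_\ell-\eta}$. Since $k\eta>4n$, we can also arrange that $(\operatorname{diam}B)^k\le\delta_\ell$.

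When all the families have been chosen, $\sum_B\psi_B=1-\prod_B(1-\zeta_B)$. The set $Q\setminus\bigcup\operatorname{int}\frac12B$ is compact and disjoint from $X_0$. If it is empty, take $\psi_0=0$. Otherwise let $\psi_0$ be $\prod_B(1-\zeta_B)$ times a cutoff which equals $1$ on this set and is compactly supported in $\{\det Hp\ne0\}\cap\operatorname{int}2Q$.

{\bf Step 3: Compactness.} Choose $r(p)>0$ so that $\|\phi-p\|_{C^2(2Q)}<r(p)$ implies $|\phi-p|\le\frac12\min_\ell\delta_\ell$ on $2Q$ and $|\det H\phi|\ge\frac12|\det Hp|$ on $\supp\psi_0$. For such $\phi$, iv) follows from \eqref{decp}. Subtracting a suitable affine function from $\phi\circ T_B$ and dividing by $\delta_\ell$ gives a function $\phi_B$ with
$$|\phi_B|\le1,\qquad |\nabla^k\phi_B|\le\delta_\ell^{-1}(\operatorname{diam}B)^k\sup_{2Q}|\nabla^k\phi|\le\sup_{2Q}|\nabla^k\phi|\quad\text{on }2Q.$$
So iii) holds for $\phi\in\mathcal C(\omega)$, whatever the value of $\omega$.

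The polynomials of degree less than $k$ with $\sup_{2Q}|p|\le2$ form a compact set. Cover it by finitely many $C^2$ balls with centers $p$ and radii $r(p)/2$. Every $\phi\in\mathcal C(\omega)$ is within $C\omega$ of its Taylor polynomial in $C^2(2Q)$. For small $\omega$ it is therefore within $r(p)$ of one of these centers. Finally take $\delta_0$ small enough for this finite list.
\end{proof}

\section{Main results and applications}

\subsection{Main results}
Fix $w\in\mathcal S(\R)$ with $\supp\hat w\subset[-1,1]$ and $|w|\ge1$ on $[-1,1]$. Each of the three proofs below produces a non-negative function $S$, bounded on bounded subsets of $[1,\infty)$, and numbers $\gamma\ge0$ and $R_0\ge1/\delta_0$ such that
\begin{equation}\label{rec}
S(R)\le CR^\gamma+\sup_{\phi\in\mathcal C(\omega)}\sum_\ell\delta_\ell^{\eta-\gamma}S(\delta_\ell R),\qquad R\ge R_0.
\end{equation}
This implies $S(R)\le C'R^\gamma$. Indeed, by \eqref{kappa} the finite number $M=\sup_{1\le R\le R_1}R^{-\gamma}S(R)$ satisfies $M\le C+\eta M$, with $C$ independent of $R_1$.

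\begin{theorem}\label{th1}
Let $n\ge1$, $k>32n(n+2)$ and $q_n\le q\le\infty$, and let $\chi$ be smooth and supported in $Q$. For every real $\phi\in C^k(2Q)$ and every $R\ge1$,
\begin{equation}\label{main}
\|e^{it\phi(D)}\chi(D)f\|_{L^q([-R,R]\times\R^n)}\le CR^{n(\frac12-\frac1q)}\|f\|_{L^q},
\end{equation}
where $C$ depends only on $n$, $k$, $\chi$ and an upper bound for $\|\phi\|_{C^k(2Q)}$.
\end{theorem}
\begin{proof}
Bernstein's inequality $\|\psi\|_A\le C\|\psi\|_{L^2}^{1/2}\|\psi\|_{H^n}^{1/2}$ gives
\begin{equation}\label{L1}
\|e^{it\phi}\tilde\chi\|_A\le C(1+|t|)^{n/2}\quad\text{for any fixed }\tilde\chi\in C_c^\infty(\operatorname{int}2Q).
\end{equation}
This proves the case $q=\infty$. By interpolation we may assume $q=q_n$, so that $\theta=\frac1{n+2}$ and $\frac1q=\frac{n\theta}2$. Apply Proposition \ref{prop} with $\eta=\theta/8$. After multiplying $\phi$ by a small constant and rescaling $t$, we may assume $\phi\in\mathcal C(\omega)$.

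Let $S(R)$ be the best constant in
$$R^{-1/q}\|w(t/R)e^{it\phi(D)}f\|_{L^q(\R^{n+1})}\le S(R)\|f\|_{L^q}$$
for all $\phi\in\mathcal C(\omega)$ and all Schwartz functions with $\supp\hat f\subset Q$. By \eqref{L1}, $S(R)\le CR^{n/2}$. It suffices to prove \eqref{rec} with $\gamma=n\theta-\frac1q=\frac{n\theta}2$ and $R_0=1/\delta_0$. Write $f=\psi_0(D)f+\sum_Bf_B$, where $f_B=\psi_B(D)f$.

{\bf Step 1: The non-degenerate part.} Let $K_t=\mathcal F^{-1}(e^{it\phi}\psi_0)$. On $\supp\psi_0$ we have $|\det H\phi|\ge\delta_0$, and $\phi$ is bounded in $C^k$. Stationary phase and the Stein-Tomas theorem \cite[Chapters VIII and IX]{St} therefore give $\|K_t*g\|_{L^q(\R^{n+1})}\le C\|g\|_{L^2}$, uniformly in $\phi$.

We localize as in \cite{F}. If $T\ge1$, $|t|\le T$ and $|x|\ge C_1T$, integration by parts gives $|K_t(x)|\le C|x|^{-n-1}$. Tile $\R^n$ by cubes $\Delta$ of side $T$, and let $\Delta^*$ be a sufficiently large fixed dilate of $\Delta$. On $[-T,T]\times\Delta$,
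$$|K_t*f|\le|K_t*(f1_{\Delta^*})|+C(1+|\cdot|)^{-n-1}*|f|.$$
The first term has $L^q$ norm at most $C\|f\|_{L^2(\Delta^*)}\le CT^{n\theta}\|f\|_{L^q(\Delta^*)}$. Summing the $q$-th powers and using $\frac1q\le n\theta$, we obtain
\begin{equation}\label{nondeg}
\|K_t*f\|_{L^q([-T,T]\times\R^n)}\le CT^{n\theta}\|f\|_{L^q}.
\end{equation}
Since $w$ decays rapidly, this part contributes at most $CR^\gamma$ to $S(R)$.

{\bf Step 2: The degenerate part.} Interpolating between $L^2$ and $L^\infty$, by i) and ii) of Proposition \ref{prop}, we have
\begin{equation}\label{recomb}
\Big(\sum_{B\in\cB_\ell}\|f_B\|_{L^q}^q\Big)^{1/q}\le\delta_\ell^{-\eta}\|f\|_{L^q}.
\end{equation}
Let $B\in\cB_\ell$ and $F_B=w(t/R)e^{it\phi(D)}f_B$. The space-time Fourier transform of $F_B$ is supported where $\xi\in B$ and $|\tau-\phi(\xi)|\le1/R\le\delta_\ell$. Change the frequency variable by $T_B$, and take $\delta_\ell t$ as the new time. The affine function in iii) only produces a translation and a unimodular factor at each time. Hence
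$$R^{-1/q}\|F_B\|_{L^q}\le S(\delta_\ell R)\|f_B\|_{L^q}.$$
Together with iv) and \eqref{recomb}, this gives
$$R^{-1/q}\Big\|\sum_{B\in\cB_\ell}F_B\Big\|_{L^q}\le\delta_\ell^{-\theta\kappa_\ell-2\eta}S(\delta_\ell R)\|f\|_{L^q}.$$
By \eqref{kappa}, $\theta\kappa_\ell+2\eta\le\frac{(n-1)\theta}2+3\eta=\gamma-\eta$. Summing in $\ell$ proves \eqref{rec}.
\end{proof}

\begin{example}\label{ex1}
The bound \eqref{main} is optimal whenever $\chi\det H\phi\not\equiv0$. Let $\hat g\ne0$ be a bump function supported where $\chi\det H\phi\ne0$, and put $f=e^{-iR\phi(D)/2}g$. Then $\|f\|_{L^2}\approx1$ and $\|f\|_{L^\infty}\le CR^{-n/2}$, so $\|f\|_{L^q}\le CR^{-n\theta}$. The times near $R/2$ make the left side of \eqref{main} at least a positive constant.
\end{example}

\begin{remark}
The Stein-Tomas exponent entered only through \eqref{nondeg}. Step 2 needs $q\le q_n$ and $n\theta-\frac1q>\frac{(n-1)\theta}2$, with $\eta$ small and $k$ large. Thus, for $\frac{2(n+3)}{n+1}<q\le q_n$, our proof reduces \eqref{main} for arbitrary phases to the uniform estimate \eqref{nondeg} for non-degenerate ones. We do not prove \eqref{nondeg} for $q<q_n$.
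\end{remark}

Next we consider smoothing measured by the Hessian determinant. For $g$ supported in $Q$, put
$$E_\phi g(t,x)=\int e^{i(t\phi(\xi)+x\cdot\xi)}g(\xi)\,d\xi.$$

\begin{theorem}\label{th2}
Let $q=q_n$ and $\beta>\frac1{2(n+2)}$. There exists $k=k(n,\beta)$ such that for every real $\phi\in C^k(2Q)$,
\begin{equation}\label{hess}
\big\|E_\phi\big(|\det H\phi|^\beta g\big)\big\|_{L^q(\R^{n+1})}\le C\|g\|_{L^q(Q)},
\end{equation}
where $C$ depends only on $n$, $\beta$ and an upper bound for $\|\phi\|_{C^k(2Q)}$.
\end{theorem}
\begin{proof}
Write $\beta=\frac\theta2+b$. Since $\det H\phi$ is bounded, we may assume $0<b<\frac\theta2$. Apply Proposition \ref{prop} with $\eta=b/3$, and normalize $\phi$ as before. Let $S(R)$ be the best constant in \eqref{hess} for $\phi\in\mathcal C(\omega)$, with the factor $w(t/R)$ inserted on the left. The Hausdorff-Young inequality gives $S(R)\le CR^{1/q}$.

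Let $R\ge1/\delta_0$. By the Stein-Tomas theorem, $\psi_0g$ contributes at most $C\|g\|_{L^2}\le C\|g\|_{L^q}$. Let $B\in\cB_\ell$ and $v=|B|/|Q|$. Then $(\det H\phi)\circ T_B=\delta_\ell^nv^{-2}\det H\phi_B$. After changing variables, the contribution of $\psi_Bg$ has norm at most
$$v^{1-\frac2q}\delta_\ell^{-\frac1q}(\delta_\ell^nv^{-2})^\beta S(\delta_\ell R)\|\psi_Bg\|_{L^q}=v^{\theta-2b}\delta_\ell^{nb}S(\delta_\ell R)\|\psi_Bg\|_{L^q}.$$
We use iv), the bound $v\le\delta_\ell^{\kappa_\ell-\eta}$, and $\sum_B\|\psi_Bg\|_{L^q}^q\le\|g\|_{L^q}^q$. The family $\cB_\ell$ then contributes at most $S(\delta_\ell R)\|g\|_{L^q}$ times $\delta_\ell$ to the power
$$-\theta\kappa_\ell-\eta+(\theta-2b)(\kappa_\ell-\eta)+nb\ge b(n-2\kappa_\ell)-(1+\theta)\eta\ge b-2\eta=\eta.$$
So \eqref{rec} holds with $\gamma=0$. Hence $S$ is bounded, and we let $R\to\infty$.
\end{proof}

\begin{example}
The phases $\phi=c|\xi|^2$ with $c\to0$ show that Theorem \ref{th2} fails for $\beta<\frac1{2(n+2)}$. On the other hand, let $d\sigma=|\det H\phi|^{1/(n+2)}d\xi$ be the affine surface measure on the graph of $\phi$ over $Q$. Taking $\beta=\frac{1-1/q_n}{n+2}$ gives
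$$\|\widehat{h\,d\sigma}\|_{L^{q_n}(\R^{n+1})}\le C\|h\|_{L^{q_n}(d\sigma)}.$$
Thus an affine restriction estimate holds at the Stein-Tomas exponent for every compact piece of a smooth hypersurface.
\end{example}

For phases homogeneous of degree one, we work in $n+1$ space dimensions, so that the exponents keep their meaning.

\begin{theorem}\label{th3}
Let $\rho\in C^\infty(\R^{n+1}\setminus\{0\})$ be real and positively homogeneous of degree one, and let $\chi\in C_c^\infty(\R^{n+1}\setminus\{0\})$. If $q_n\le q\le\infty$, $\epsilon>0$ and $R\ge1$, then
$$\|e^{it\rho(D)}\chi(D)f\|_{L^q([-R,R]\times\R^{n+1})}\le C_\epsilon R^{n(\frac12-\frac1q)+\epsilon}\|f\|_{L^q}.$$
\end{theorem}
\begin{proof}
The decomposition into sectors of aperture $(1+|t|)^{-1/2}$ gives $\|e^{it\rho}\chi\|_A\le C(1+|t|)^{n/2}$ without any curvature assumption \cite{SSS}. So we may again assume $q=q_n$.

Fix $\zeta\in C_c^\infty(\R)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Take $\eta<\min(\epsilon/5,\,1/(2\|\zeta\|_A))$, and use the version of Proposition \ref{prop} with $\psi_0=0$. For a small $\sigma_0>0$, put
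$$\Sigma=\{(\xi,\sigma)\in\R^n\times\R;\ |\sigma-1|\le\sigma_0,\ \xi/\sigma\in Q\},\qquad\rho_\phi(\xi,\sigma)=\sigma\phi(\xi/\sigma).$$
Define $S(R)$ as in the proof of Theorem \ref{th1}, with $\rho_\phi$ in place of $\phi$ and with $\supp\hat f\subset\Sigma$. It is locally bounded, as before. By a finite partition of unity, rotations and dilations, it suffices to prove \eqref{rec} with $\gamma=\frac{n\theta}2+5\eta$.

Define $f_B$ by the multiplier $\psi_B(\xi/\sigma)\zeta((\sigma-1)/\sigma_0)$. Its $A$ norm equals that of $\psi_B(\xi/(1+\sigma_0s))\zeta(s)$, which tends to $\|\psi_B\|_A\|\zeta\|_A$ as $\sigma_0\to0$. Only finitely many $\psi_B$ occur, and $2\|\zeta\|_A\le1/\eta\le\delta_\ell^{-\eta}$. So for small $\sigma_0$, \eqref{recomb} holds with $\delta_\ell^{-2\eta}$ on the right.

For small $\sigma_0$ we also have $\xi\in B$ and $|\rho_\phi(\xi,\sigma)-\phi(\xi)|\le\delta_0/2$ on $\supp\hat f_B$. If $R\ge2/\delta_0$, we may therefore apply iv) after projecting away the variable $\sigma$.

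The linear map $(\xi,\sigma)\mapsto(\sigma T_B(\xi/\sigma),\sigma)$ pulls $\supp\hat f_B$ back into $\Sigma$. It turns $\rho_\phi$ into $\delta_\ell\rho_{\phi_B}$ plus a linear function. Arguing as in Step 2 above, we obtain
$$S(R)\le\sup_\phi\sum_\ell\delta_\ell^{-\theta\kappa_\ell-3\eta}S(\delta_\ell R).$$
Since $\theta\kappa_\ell+3\eta\le\frac{n\theta}2+4\eta=\gamma-\eta$, this is \eqref{rec}.
\end{proof}

\subsection{Smoothing effects for dispersive equations}
We return to \eqref{cauchy}. As in \cite{HHZ}, the symbol may have different orders at the origin and at infinity. We keep only the upper bounds:
\begin{equation}\label{symbol}
|\partial^\alpha a(\xi)|\le C_\alpha\big(|\xi|^{m_1}+|\xi|^{m_2}\big)|\xi|^{-|\alpha|},\qquad\xi\ne0,\quad 0<m_1\le m_2.
\end{equation}

\begin{corollary}\label{cor1}
Let $a\in C^\infty(\R^n\setminus\{0\})$ be real and satisfy \eqref{symbol}. If $q_n\le q<\infty$ and $s=m_2(n\theta-\frac1q)$, then for all $T\ge1$,
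\begin{equation}\label{ls}
\|e^{ita(D)}u_0\|_{L^q([-T,T]\times\R^n)}\le CT^{n\theta}\|u_0\|_{B^s_{q,2}}.
\end{equation}
Moreover,
\begin{equation}\label{max}
\Big\|\sup_{|t|\le1}|e^{ita(D)}u_0|\Big\|_{L^q(\R^n)}\le C\|u_0\|_{B^{m_2n\theta}_{q,1}}.
\end{equation}
\end{corollary}
\begin{proof}
Let $1=\sum_\lambda\chi(\xi/\lambda)$ be a Littlewood-Paley decomposition with $\lambda\in2^{\mathbb Z}$, and put $\Lambda=\lambda^{m_1}+\lambda^{m_2}$. The phases $\Lambda^{-1}a(\lambda\,\cdot)$ are bounded in $C^k$ near $\supp\chi$, which we cover by finitely many small cubes. If $T\Lambda\ge1$, Theorem \ref{th1} and scaling show that $u_\lambda=\chi(D/\lambda)u_0$ satisfies
\begin{equation}\label{dyadic}
\|e^{ita(D)}u_\lambda\|_{L^q([-T,T]\times\R^n)}\le CT^{n\theta}\Lambda^{n\theta-\frac1q}\|u_\lambda\|_{L^q}.
\end{equation}
The terms with $\lambda\le1$ sum geometrically, since $n\theta>\frac1q$. Those with $\lambda>1$ are summed by the Littlewood-Paley inequality.

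If $T\Lambda<1$, then $\|(e^{ita}-1)\chi(\cdot/\lambda)\|_A\le CT\Lambda$ for $|t|\le T$. So all these frequencies together give an operator bounded on $L^q$ uniformly for $|t|\le T$. They contribute at most $CT^{1/q}\|u_0\|_{L^q}$. This proves \eqref{ls}.

For \eqref{max}, apply the inequality $\sup|v|^q\le\|v\|_q^q+q\|v\|_q^{q-1}\|v'\|_q$ on $[-1,1]$ in the variable $t$. Use it for each piece with $\Lambda\ge1$, together with \eqref{dyadic} and $\|a(D)u_\lambda\|_{L^q}\le C\Lambda\|u_\lambda\|_{L^q}$, and once more for the sum of the remaining pieces.
\end{proof}

\begin{example}
Let $a$ be any real polynomial of degree $m\ge2$. After its constant term is removed, it satisfies \eqref{symbol} with $m_1=1$ and $m_2=m$. If its principal part $a_m$ has $\det Ha_m\not\equiv0$, then Example \ref{ex1}, applied to $\lambda^{-m}a(\lambda\,\cdot)$ with $R=\lambda^m$, shows that $s$ in \eqref{ls} cannot be lowered. This covers all elliptic polynomials, as well as the Zakharov-Kuznetsov symbol $\xi_1|\xi|^2$.

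Theorem \ref{th2} applies to the same rescaled phases. Summing over dyadic $\lambda\ge1$ gives, for every $b>0$,
$$\big\||\det Ha(D)|^{\frac1{2(n+2)}+b}e^{ita(D)}u_0\big\|_{L^{q_n}(\R^{n+1})}\le C\big\|(1+|\xi|)^{s}\hat u_0\big\|_{L^{q_n}},\qquad s>\tfrac n{n+2}+n(m-2)b.$$
At $b=0$ and $s=\frac n{n+2}$, the norm on the right scales like the $L^2$ norm in \eqref{kpv}.
\end{example}

We finish with spectral multipliers. No assumption is made on the curvature of the level surface $\{a=1\}$.

\begin{corollary}\label{cor2}
Let $a\in C^\infty(\R^{n+1}\setminus\{0\})$ be positive and homogeneous of degree $m>0$. Let $1\le p\le\infty$ satisfy $|\frac1p-\frac12|\ge\frac1{n+2}$. If $F$ is supported in $[\frac12,2]$ and $s>(n+1)|\frac1p-\frac12|$, then
$$\|F(a(D))\|_{L^p(\R^{n+1})\to L^p(\R^{n+1})}\le C\|F\|_{H^s(\R)}.$$
In particular, $(1-a(D))_+^\alpha$ is bounded on $L^p(\R^{n+1})$ for $\alpha>(n+1)|\frac1p-\frac12|-\frac12$.
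\end{corollary}
\begin{proof}
By duality we may take $p=q\ge q_n$. Replacing $a$ by $a^{1/m}$ and $F(r)$ by $F(r^m)$, we may assume for the first assertion that $m=1$, with $F$ supported in a fixed compact subset of $(0,\infty)$. For a suitable $\chi\in C_c^\infty(\R^{n+1}\setminus\{0\})$,
$$F(a(D))f=\frac1{2\pi}\int\hat F(t)\,e^{ita(D)}\chi(D)f\,dt.$$
By H\"older's inequality and Theorem \ref{th3}, the part with $1+|t|\approx2^j$ has $L^q$ norm at most
$$C2^{j(\theta+n\theta+\epsilon)}\|\hat F\|_{L^2(1+|t|\approx2^j)}\|f\|_{L^q}.$$
This is summable in $j$ when $\epsilon$ is small.

For the last assertion, $(1-r)_+^\alpha$ belongs to $H^s$ near $r=1$ whenever $s<\alpha+\frac12$. The rest of the multiplier is a function in $C_c^\infty$ plus dyadic pieces at $|\xi|\approx2^{-j}$ with $A$ norm $O(2^{-jm})$.
\end{proof}

\begin{remark}
The Bochner-Riesz index in Corollary \ref{cor2} is the same as for the sphere. It cannot be lowered for any $a$. The compact surface $\{a=1\}$ always has a point of non-zero Gaussian curvature, and the usual necessary condition follows by localizing the multiplier there.
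\end{remark}

\end{document}
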